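\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title[The radial intercritical wave equation in two dimensions]{Global well-posedness and scattering for the radial, defocusing, intercritical wave equation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the defocusing wave equation on $\R^{1+2}$, for every real power $p>5$ and all radial data in the critical Sobolev space. The proof uses a Morawetz multiplier whose length scale is chosen from the solution. The same multiplier gives Morawetz's inequality in the plane for these powers, without symmetry.
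\end{abstract}
\maketitle

\section{Introduction}
We study real-valued solutions of
\begin{equation}\label{nlw}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),\qquad x\in\R^2,\qquad 5<p<\infty .
\end{equation}
Put
\[
\alpha=\frac{2}{p-1},\qquad s_c=1-\alpha .
\]
The map $u\mapsto\lambda^{\alpha}u(\lambda t,\lambda x)$ preserves both \eqref{nlw} and the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm of the data. The condition $p>5$ says that $\frac12<s_c<1$, so it describes the whole range between the conformal regularity and the energy. Small data and short times are understood.

\begin{theorem}\label{t:lwp}
Equation \eqref{nlw} is locally well-posed in $\dot H^{s_c}\times\dot H^{s_c-1}$, and small data give global, scattering solutions.
\end{theorem}
\begin{proof} See \cite{LS}. \end{proof}

\begin{definition}[Scattering]
A global solution scatters if there are free waves $u^\pm$ such that $(u-u^\pm,u_t-u_t^\pm)\to0$ in $\dot H^{s_c}\times\dot H^{s_c-1}$ as $t\to\pm\infty$.
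\end{definition}

Large data are expected to scatter as well. The difficulty is that the conserved energy
\[
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1},
\]
is infinite for general critical data, and does not control the critical norm when it is finite. For radial data in three dimensions, Dodson overcame this difficulty.

\begin{theorem}\label{t:dodson}
On $\R^3$, for $3\le p<5$, all radial data in the critical Sobolev space give global, scattering solutions of the defocusing equation.
\end{theorem}
\begin{proof} See \cite{D1} for $p=3$ and \cite{D2} for $3<p<5$. \end{proof}

Higher dimensions are treated in \cite{D4}. These arguments use Morawetz's inequality \cite{M} and Hardy's inequality. In the plane Hardy's inequality is false, and the Morawetz multiplier produces a term of the wrong sign. Weaker substitutes were found in \cite{N} and \cite{LSW}. Large data scattering in the plane has been proved for finite energy data with spatial decay \cite{GP,GV2,WY,LSW}, and Wei and Yang \cite{WY} record the problem in the critical space as open. We solve the radial problem for all intercritical powers.

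\begin{theorem}\label{t:main}
Let $p>5$. For all radial $(u_0,u_1)\in\dot H^{s_c}(\R^2)\times\dot H^{s_c-1}(\R^2)$, the solution of \eqref{nlw} is global and scatters. There is a function $\Lambda_p:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{unif}
\|u\|_{L^{3(p-1)/2}_{t,x}(\R\times\R^2)}+\sup_t\|(u,u_t)\|_{\dot H^{s_c}\times\dot H^{s_c-1}}\le\Lambda_p\big(\|(u_0,u_1)\|_{\dot H^{s_c}\times\dot H^{s_c-1}}\big).
\end{equation}
\end{theorem}

The multiplier used in the proof also gives the Morawetz inequality in its classical form.

\begin{theorem}\label{t:mor}
Let $p>5$, and let $u$ solve \eqref{nlw} with data in $H^1\times L^2$, not necessarily radial. Then
\[
\int_\R\int_{\R^2}\frac{|u|^{p+1}}{|x|}\,dx\,dt\lesssim_p E(u).
\]
\end{theorem}

\begin{remark}
The proof of Theorem \ref{t:main} does not cover nonradial data or the endpoint $p=5$, and it does not give an explicit $\Lambda_p$.
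\end{remark}

\subsection{Outline of the proof}
We write $u=v+w$, where $w$ is small in the critical norm and $v$ has finite energy. This is the Fourier truncation method of \cite{B,KPV}. At critical regularity it was developed in \cite{D1,D2,D3}, together with a conformal energy inside a forward light cone that goes back to \cite{S}. A related iteration over dyadic times was recently used for the Schr\"odinger equation in \cite{CSSWZ}.

In Section 2 we choose the splitting so that $w$ has frequency at least $N$, where $N$ decreases in time. The equation for $w$ receives the nonlinearity wherever $|u|\lesssim|w|$. The error in the equation for $v$ is then $O(|v|^{p-1}|w|)$, up to a low frequency term. In particular the term $|w|^{p-1}|v|$, for which one would want Hardy's inequality, does not appear.

In Section 3 we estimate the energy $Q$ of $v$ associated with the scaling vector field. A bound $Q(t)\lesssim t^{\sigma}$ with $\sigma<1-2\alpha$ implies scattering. This bound follows by induction on dyadic times from one error estimate, Theorem \ref{t:err}.

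In Section 4 we truncate the Morawetz multiplier at a radius $h(t)$. The term of the wrong sign is then bounded by a small part of the potential energy plus $Ch^{-1-2\alpha}$. The good term is $h^{-1}$ times the energy in the disc of radius $h$, so it dominates whenever that energy is much larger than $h^{-2\alpha}$. We choose $h(t)$ to follow the times at which this happens. Time-dependent scales in Morawetz estimates were used for the mass-critical Schr\"odinger equation in \cite{D0}.

Section 5 proves Theorem \ref{t:err}, using this estimate near the origin and a flux estimate near the cone. Section 6 derives \eqref{unif} by concentration compactness, following \cite{BG,KM}.

\section{Local theory and the splitting of the solution}
Write $F(u)=|u|^{p-1}u$, $G(u)=|u|^{p+1}/(p+1)$, $\Box=\partial_t^2-\Delta$, $r=|x|$, $\vec u=(u,u_t)$ and $B_R=\{r<R\}$. Let $\cH$ be the space of radial pairs in $\dot H^{s_c}\times\dot H^{s_c-1}$. The projection $P_{\le N}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$. Put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Implicit constants depend only on $p$ unless otherwise indicated.

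\begin{theorem}\label{t:str}
If $4<a\le b<\infty$ and $\varphi$ is radial, then
\[
\|e^{\pm it|\nabla|}P_N\varphi\|_{L^a_tL^b_x(\R\times\R^2)}\lesssim_{a,b}N^{1-\frac1a-\frac2b}\|P_N\varphi\|_{L^2}.
\]
\end{theorem}
\begin{proof}
For $a=b$ see \cite{GW}. The general case follows by Bernstein's inequality.
\end{proof}

Let $\rho=2p/(1+\alpha)$, so that $\rho>p$ and $\frac1p+\frac2\rho=\alpha$. Set
\[
X=L^p_tL^\rho_x,\qquad Y=L^1_tL^{\rho/p}_x .
\]
Since $L^{\rho/p}\subset\dot H^{-\alpha}=\dot H^{s_c-1}$, Theorem \ref{t:str}, Littlewood--Paley theory and Minkowski's inequality give, for radial $z$,
\begin{equation}\label{lin}
\|z\|_X+\|z\|_{L^{3(p-1)/2}_{t,x}}+\|\vec z\|_{L^\infty_t\cH}\lesssim\|\vec z(t_0)\|_{\cH}+\|\Box z\|_Y .
\end{equation}
By H\"older's inequality,
\[
\|F(z)-F(z')\|_Y\lesssim(\|z\|_X+\|z'\|_X)^{p-1}\|z-z'\|_X.
\]
Contraction in $X$ and subdivision of the time interval now give the usual radial theory.
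\begin{itemize}
\item[(a)] Each datum in $\cH$ has a unique maximal solution that is locally in time in $X$. If its $X$ norm on the maximal interval is finite, it is global and scatters.
\item[(b)] If the free evolution of the data is small in $X(\R)$, so is the solution. Each free wave with data in $\cH$ is the scattering state of a solution defined near $t=+\infty$, and of one defined near $t=-\infty$.
\item[(c)] Suppose $\|\tilde u\|_{X(I)}\le A$, and $\|\Box\tilde u+F(\tilde u)\|_{Y(I)}+\|\vec{\tilde u}(t_0)-\vec u(t_0)\|_\cH$ is small enough in terms of $A$. Then the solution $u$ exists on $I$ and $\|u\|_{X(I)}\le A+1$.
\end{itemize}
Radial $C_c^\infty$ data give global solutions in $C(\R;H^2\times H^1)$ with compact support at each time. This is classical, and follows from conservation of energy and $H^1\subset L^m$ for $2\le m<\infty$; see \cite{GV1}. Our main task is the following a priori estimate.

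\begin{theorem}\label{t:apriori}
There is $\epsilon=\epsilon(p)>0$ with the following property. Let $\vec\phi\in C_c^\infty(B_1)^2$ be radial. Then every solution with radial $C_c^\infty$ data at time $1$ and $\|\vec u(1)-\vec\phi\|_\cH\le\epsilon$ satisfies $\|u\|_{X([1,\infty))}\le C(\vec\phi)$.
\end{theorem}

Theorem \ref{t:apriori} implies Theorem \ref{t:main}, apart from \eqref{unif}. Indeed, any datum in $\cH$ is within $\epsilon/2$ of a radial test function, which after rescaling is supported in $B_1$. Translate the initial time to $1$, apply Theorem \ref{t:apriori} to a sequence of test functions converging to the datum, and use (c) and (a). The other time direction is symmetric.

Fix $u$ and $\vec\phi$ as in Theorem \ref{t:apriori}, and a large $N_0$ to be chosen later. Let $\sigma=\frac12-\alpha>0$. For $k\ge0$ let $T_k=2^k$ and $I_k=[T_k,T_{k+1})$, and define $N_k$ and $D_k$ by
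\begin{equation}\label{Dk}
D_k=T_kN_k^{2\alpha}=N_0^{2\alpha}T_k^{\sigma}.
\end{equation}
The sequence $N_k$ is decreasing. We define $\omega$ and $w$ on $[1,\infty)\times\R^2$ by
\begin{equation}\label{omega}
\Box\omega=-H,\qquad\vec\omega(1)=\vec u(1)-\vec\phi,\qquad w=P_{>N_k}\omega\ \text{ on } I_k,
\end{equation}
where
\[
H=\begin{cases}F(\omega),& r\ge t,\\ \operatorname{sgn}(u)\min(|u|,3|w|)^p,& r<t.\end{cases}
\]

\begin{lemma}\label{l:split}
For small $\epsilon$, \eqref{omega} has a radial solution with
\begin{equation}\label{small}
\|\omega\|_X+\|w\|_X+\|\vec\omega\|_{L^\infty_t\cH}+\|H\|_Y\lesssim\epsilon,
\end{equation}
uniformly in $N_0$, and $\omega=u$ for $r\ge t$. On $I_k$ the function $v=u-w$ satisfies $\vec v\in C(H^1\times L^2)$ and $\Box v+F(v)=f\in L^1_tL^2_x$, where
\begin{equation}\label{f}
|f|\lesssim|v|^{p-1}|w|+|g|\quad\text{for } r<t,\qquad \|g\|_{L^1_tL^2_x(I_k\times\R^2)}\lesssim\epsilon N_k^\alpha .
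\end{equation}
\end{lemma}
\begin{proof}
The map $\omega\mapsto w$ is bounded on $X$. Also
\[
|\min(a,b)^p-\min(a,b')^p|\le|b^p-b'^p|\qquad\text{for } a,b,b'\ge0.
\]
Hence $\omega\mapsto H$ obeys the same Lipschitz estimate from $X$ to $Y$ as $F$, with a constant independent of $u$. Contraction gives $\omega$ and \eqref{small}.

Let $y=(u-\omega)1_{r\ge t}$. The data of $u-\omega$ are supported in $B_1$, and sources in $\{r<t\}$ do not influence $\{r>t\}$. So \eqref{lin} gives
\[
\|y\|_{X([1,T])}\lesssim\big\|(|u|+|\omega|)^{p-1}y\big\|_{Y([1,T])}
\]
for every finite $T$. Subdividing $[1,T]$ shows that $y=0$.

It follows that $|H|\le|u|^p$ everywhere, so $\vec\omega\in C(H^1\times L^2)$. On $I_k$,
\[
f=\big[F(v)-F(u)+H\big]+g,\qquad g=-P_{\le N_k}H .
\]
The bound on $g$ follows from \eqref{small} and $Y\subset L^1_t\dot H^{-\alpha}$. Now let $r<t$. If $|u|\le3|w|$, the bracket equals $F(v)$, and $|v|\le4|w|$. If $|u|>3|w|$, then $|v|\ge2|w|$, and both $F(v)-F(u)$ and $H$ are $O(|v|^{p-1}|w|)$.
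\end{proof}

The multiplier identities below are computed for smooth functions. By mollification in $x$, their integrated forms extend to all $v$ with $\vec v\in C(H^1\times L^2)$ and $\Box v\in L^1_tL^2_x$.

\section{Proof of global well-posedness and scattering}
For radial $v$ put $Sv=tv_t+rv_r+\frac12v$ and
\begin{equation}\label{Q}
Q(t)=Q[v](t)=\frac1{2t}\int_{B_t}\Big[(Sv)^2+(t^2-r^2)v_r^2+\frac34v^2\Big]dx+t\int_{B_t}G(v)\,dx .
\end{equation}
On the cone $r=t$ we have $Sv=t\frac{d}{dt}[v(t,t)]+\frac12v(t,t)$, which depends only on the restriction of $v$ to the cone.

\begin{lemma}\label{l:Q}
If $\Box v+F(v)=f$, then
\begin{equation}\label{dQ}
Q'(t)=2\pi\,(Sv)(t,t)^2-\frac{p-5}2\int_{B_t}G(v)\,dx+\int_{B_t}f\,Sv\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Let
\[
J=te(v)+v_t\big(rv_r+\tfrac12v\big),\qquad \mathbf K=Sv\,\nabla v+x\big(\tfrac12v_t^2-\tfrac12|\nabla v|^2-G(v)\big).
\]
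Differentiating gives
\[
\partial_tJ-\operatorname{div}\mathbf K=3G(v)-\tfrac12vF(v)+fSv=-\tfrac{p-5}2G(v)+fSv .
\]
On $r=t$ we have $J+\mathbf K\cdot x/r=(v_t+v_r)Sv$. Moreover $\frac{d}{dt}\big[\frac\pi2tv(t,t)^2\big]=\pi vSv$. Therefore the derivative of
\[
\int_{B_t}J\,dx+\frac\pi2tv(t,t)^2
\]
is the right side of \eqref{dQ}. This quantity equals $Q$, because
\[
J-tG(v)=\frac1{2t}\Big[(Sv)^2+t^2v_r^2-\big(rv_r+\tfrac12v\big)^2\Big]
\]
and
\[
\int_{B_t}\big(rv_r+\tfrac12v\big)^2dx=\int_{B_t}\big(r^2v_r^2-\tfrac34v^2\big)dx+\pi t^2v(t,t)^2 .\qedhere
\]
\end{proof}

For $1\le t\le2$, solving for $v_t$ in the definition of $Sv$ gives
\begin{equation}\label{coer}
\int_{B_t}\big[(Sv)^2+(t-r)(v_t^2+v_r^2)+v^2+G(v)\big]dx\lesssim Q(t).
\end{equation}
There is $r_0\in[\frac14,\frac12]$ with $v(t,r_0)^2\lesssim Q$. Integrating $v_r$ from $r_0$ gives
\[
v^2\lesssim Q\,\big(1+|\log r|+|\log(t-r)|\big),
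\]
and so
\begin{equation}\label{Lm}
\|v(t)\|_{L^m(B_t)}\lesssim_m Q(t)^{1/2},\qquad 1\le t\le2,\quad 1\le m<\infty .
\end{equation}
The last term of \eqref{dQ} is controlled by the next theorem, whose proof is postponed to Section 5.

\begin{theorem}\label{t:err}
Let $1<T\le2$, $N>0$ and $\Gamma=\{1\le t\le T,\ r<t\}$. Let $v$ be radial, with $\vec v\in C([1,T];H^1\times L^2)$ and $f=\Box v+F(v)\in L^1_tL^2_x$. Assume that $|f|\lesssim|v|^{p-1}|w|+|g|$ on $\Gamma$, where $w$ is radial with spatial Fourier support in $|\xi|\ge N$. Assume also that
\[
\|w\|_{L^\infty_t\dot H^{s_c}}\lesssim\epsilon,\qquad\|g\|_{L^1_tL^2_x}\lesssim\epsilon N^\alpha,\qquad\sup_{[1,T]}Q\le N^{2\alpha}.
\]
If $\epsilon$ is small enough, depending only on $p$ and the implicit constants, then
\[
\iint_\Gamma|f|\,|Sv|\,dx\,dt\lesssim\epsilon N^{2\alpha}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:apriori}]
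Let $z=P_{\le N_k}\omega$. By \eqref{small}, $\dot H^{s_c}\subset L^{p-1}$ and Bernstein's inequality,
\begin{equation}\label{z}
\|\nabla_{t,x}z\|_{L^\infty_tL^2_x}+\|z\|_{L^\infty_{t,x}}+\|\Box z\|_{L^1_tL^2_x}\lesssim\epsilon N_k^\alpha,\qquad\|z\|_{L^\infty_tL^{p-1}_x}\lesssim\epsilon .
\end{equation}
Since $\int|z|^{p+1}\le\|z\|_{L^\infty}^2\|z\|_{L^{p-1}}^{p-1}$, it follows that
\begin{equation}\label{Qz}
Q[z](t)\lesssim\epsilon^2D_k\qquad\text{for } T_k\le t\le T_{k+1}.
\end{equation}
The same bound holds for $(P_{\le N_k}-P_{\le N_{k+1}})\omega$.

For $t\in I_k$ and $r\ge t$ we have $v=z$. The linear energy flux inequality and \eqref{z} give
\[
\int_{I_k}t\,(z_t+z_r)(t,t)^2dt\lesssim\epsilon^2N_k^{2\alpha}.
\]
Together with the $L^\infty$ bound in \eqref{z}, this yields
\begin{equation}\label{flux}
\int_{I_k}(Sv)(t,t)^2dt\lesssim\epsilon^2D_k .
\end{equation}

We prove by induction that $Q[v](T_k)\le\frac12D_k$. We have $\vec v(1)=\vec\phi+P_{\le N_0}\vec\omega(1)$. Hence $Q[v](1)\le C(\vec\phi)+C\epsilon^2D_0$, which is at most $\frac12D_0$ if $N_0=N_0(\vec\phi)$ is large.

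Assume the claim for $k$. The rescaling $v\mapsto T_k^\alpha v(T_kt,T_kx)$ maps $I_k$ to $[1,2)$. It multiplies both $Q$ and $\iint|f||Sv|$ by $T_k^{2\alpha-1}$. It replaces $N_k$ by $N=T_kN_k$, and
\[
T_k^{2\alpha-1}D_k=N^{2\alpha}.
\]
So by Lemma \ref{l:split}, Theorem \ref{t:err} applies as long as $Q[v]\le D_k$. By \eqref{dQ}, \eqref{flux} and continuity,
\begin{equation}\label{step}
Q[v](t)\le\big(\tfrac12+C\epsilon\big)D_k\le D_k\qquad\text{for all } t\in I_k .
\end{equation}

At time $T_{k+1}$ the pair $\vec v$ jumps by $-(P_{\le N_k}-P_{\le N_{k+1}})\vec\omega$. Each term of \eqref{Q} is a power of a seminorm, so
\[
Q[v+v']\le2^{\sigma/2}Q[v]+CQ[v'].
\]
By \eqref{step} and \eqref{Qz}, for small $\epsilon$,
\[
Q[v](T_{k+1})\le\Big(2^{\sigma/2}\big(\tfrac12+C\epsilon\big)+C\epsilon^2\Big)D_k\le\tfrac12\,2^\sigma D_k=\tfrac12D_{k+1}.
\]
This closes the induction.

The $X$ norm is scale invariant. So \eqref{Lm}, \eqref{step} and \eqref{Dk} give
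\[
\|v1_{r<t}\|_{X(I_k)}\lesssim(T_kN_k)^\alpha=N_0^\alpha T_k^{-\sigma/2},
\]
which is summable in $k$. Finally, $u=v+w$ for $r<t$ and $u=\omega$ for $r\ge t$. Thus $\|u\|_{X([1,\infty))}\lesssim N_0^\alpha+\epsilon$.
\end{proof}

\section{Local energy decay}
No symmetry is assumed in this section. Write $\cE(t,R)=\int_{B_R}e(v)\,dx$.

\begin{lemma}\label{l:mor}
Let $\Box v+F(v)=f$, and let $h(t)>0$ be Lipschitz with $|h'|\le\frac12$. Put
\[
r_h=\max(r,h(t)),\qquad Mv=\frac{rv_r+\frac12v}{r_h}.
\]
Then $\|Mv\|_{L^2(B_R)}^2\lesssim\cE(t,R)+h^{-2\alpha}$ for all $R\le\infty$. For some $c,C>0$,
\begin{equation}\label{mor}
c\,\frac{\cE(t,h)}h+c\int\frac{G(v)}{r_h}dx\le-\frac d{dt}\int v_tMv\,dx+Ch^{-1-2\alpha}+\int|f||Mv|\,dx .
\end{equation}
Suppose in addition that $h\le\frac14$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. Then \eqref{mor} holds with $\chi Mv$ and $\chi G(v)$ in place of $Mv$ and $G(v)$, if $C\int_{B_{3/4}}(e(v)+v^2)\,dx$ is added to the right side.
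\end{lemma}
\begin{proof}
By Young's inequality, for every $\delta>0$,
\begin{equation}\label{young}
v^2r_h^{-2}\le\delta G(v)+C_\delta r_h^{-2-2\alpha}.
\end{equation}
This gives the bound on $Mv$.

Let $b=b(t,r)$ and $q=b/(2r)$, and let $\nabla_\theta$ denote the angular part of the gradient. Integrating by parts,
\begin{equation}\label{id}
\begin{aligned}
-\frac d{dt}\int v_t(bv_r+qv)\,dx=\int\Big[&\frac{b_r}2(v_t^2+v_r^2)+\Big(\frac br-\frac{b_r}2\Big)|\nabla_\theta v|^2+\Big(\frac{p-1}2\,\frac br-b_r\Big)G(v)\\
&+q_rvv_r-v_t(b_tv_r+q_tv)-f(bv_r+qv)\Big]dx .
\end{aligned}
\end{equation}
Take $b=r/r_h$, so that $bv_r+qv=Mv$.

For $r<h$ we have
\[
b_r=\frac br=\frac1h,\qquad q_r=0,\qquad |b_t|\le\frac1{2h},\qquad|q_t|\le\frac1{4h^2}.
\]
There the integrand, without the term containing $f$, is at least
\[
\frac1{8h}(v_t^2+|\nabla v|^2)+\frac{p-3}{2h}G(v)-\frac{v^2}{8h^3}.
\]
For $r>h$ we have $b=1$ and $b_t=q_t=0$, and
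\[
\int_{r>h}q_rvv_r\,dx=\frac1{4h^2}\int_{\partial B_h}v^2-\frac14\int_{r>h}\frac{v^2}{r^3}dx .
\]
So the negative terms are bounded by $\frac14\int v^2r_h^{-3}dx$. By \eqref{young}, this is at most $\delta\int G(v)r_h^{-1}dx+C_\delta h^{-1-2\alpha}$. A small $\delta$ gives \eqref{mor}.

For the localized version take $b=\chi r/r_h$. The new terms contain a derivative of $\chi$. They are supported in $\frac12\le r\le\frac34$ and are $O(e(v)+v^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mor}]
Take $v=u$, assume $E=E(u)>0$, and let $K\ge1$ be large. Define $h_0(t)$ by
\[
h_0^{2\alpha}\,\cE(t,h_0)=K .
\]
Then $h_0^{-2\alpha}\le E$. The local energy inequality $\cE(t,R)\le\cE(t',R+|t-t'|)$ shows that $h_0$ is $1$-Lipschitz. On $I=[-T,T]$ put
\[
h(t)=\min_{s\in I}\big(2h_0(s)+\tfrac12|t-s|\big),\qquad\mathcal G=\{t\in I:h(t)\ge h_0(t)\}.
\]
Then $|h'|\le\frac12$, $h\le2h_0$ and $h^{-2\alpha}\le E$.

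Let $s$ attain the minimum for a given $t$. Then $h(s)=2h_0(s)$. So every $s'\in I$ with $|s'-s|\le\frac12h_0(s)$ belongs to $\mathcal G$ and satisfies $h_0(s')\sim h_0(s)$. If $h_0(s)\le4T$, these points have measure at least $\frac12h_0(s)$, and hence
\[
h(t)^{-1-2\alpha}\lesssim\int_{\mathcal G}\frac{ds'}{h_0(s')\,(h_0(s')+|t-s'|)^{1+2\alpha}} .
\]
If $h_0(s)>4T$, then $h(t)^{-1-2\alpha}\le E/T$. Integrating in $t$,
\begin{equation}\label{cover}
\int_Ih^{-1-2\alpha}dt\lesssim E+\int_{\mathcal G}h_0^{-1-2\alpha}dt,
\end{equation}
with a constant independent of $K$.

On $\mathcal G$ we have $\cE(t,h)/h\ge\frac K2h_0^{-1-2\alpha}$. Integrate \eqref{mor} over $I$, and fix $K$ large enough to absorb the last term of \eqref{cover}. This gives
\[
\int_I\int\frac{G(u)}{r_h}dx\,dt+\int_Ih^{-1-2\alpha}dt\lesssim E .
\]
For $r\ge h_0$ we have $r_h\le2r$. For $r<h_0$, rescaling to the unit disc and using the Sobolev embedding gives
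\[
\int_{B_{h_0}}\frac{|u|^{p+1}}r\,dx\lesssim_Kh_0^{-1-2\alpha}\lesssim h^{-1-2\alpha}.
\]
Add the two regions and let $T\to\infty$.
\end{proof}

\section{The error estimate}
We now prove Theorem \ref{t:err}. First suppose $N\le1$. Define $m$ by $\frac{p-1}m+\frac1{p-1}=\frac12$. By \eqref{Lm},
\[
\big\||v|^{p-1}w\big\|_{L^2(B_t)}\le\|v\|_{L^m(B_t)}^{p-1}\|w\|_{L^{p-1}}\lesssim\epsilon N^2\le\epsilon N^\alpha .
\]
Since $\|Sv\|_{L^2(B_t)}\lesssim N^\alpha$, the theorem follows in this case.

From now on $N\ge1$. Set
\begin{equation}\label{exp}
\beta=\frac{2(p-1)}{p+3}\in(1,2),\qquad\nu=\frac{\beta-1}2\in\big(0,\tfrac12\big),\qquad\text{so that}\quad2\alpha\beta=1-2\nu .
\end{equation}
Also let
\[
\cI=\|f\|_{L^1_tL^2_x([1,T]\times B_{3/4})}<\infty,\qquad A=N^{2\alpha}+N^\alpha\cI .
\]
By \eqref{coer},
\begin{equation}\label{int}
\cE(t,\tfrac34)+\|v(t)\|^2_{L^2(B_{3/4})}\lesssim N^{2\alpha}.
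\end{equation}

\medskip\noindent\textbf{Step 1, pointwise bounds.}
For $R\le\frac12$ and $R/2\le r\le R$ we claim that
\begin{equation}\label{ann}
|v(t,r)|^{\frac{p+3}2}\lesssim R^{-1}\cE(t,R)+R^{-1-2\alpha}.
\end{equation}
At some point of $[R/2,R]$ we have $|v|^{p+1}\lesssim R^{-2}\cE(t,R)$, and by Young's inequality \eqref{ann} holds at that point. It extends to the whole interval because $\big|\partial_r|v|^{(p+3)/2}\big|\lesssim e(v)$.

Next, start from \eqref{ann} at $r=\frac12$ and integrate $|v|^{(p+1)/2}|v_r|$ in $r$, using \eqref{coer}. For $\frac1{16}\le r<t$ this gives $|v|^{(p+3)/2}\lesssim N^{2\alpha}(t-r)^{-1/2}$. Raising to the power $\beta$,
\begin{equation}\label{out}
|v(t,r)|^{p-1}\lesssim N^{1-2\nu}(t-r)^{-\beta/2},\qquad\tfrac1{16}\le r<t .
\end{equation}

The frequency support of $w$ and the Sobolev embedding give the first two of the bounds
\begin{equation}\label{w}
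\|w\|_{L^2}\lesssim\epsilon N^{-s_c},\qquad\|w\|_{L^{2/(1-\nu)}}\lesssim\epsilon N^{\nu-s_c},\qquad r^{1/2}|w|\lesssim\epsilon N^{\frac12-s_c}.
\end{equation}
For the third, apply the radial inequality $r|\varphi|^2\lesssim\|\varphi\|_{L^2}\|\nabla\varphi\|_{L^2}$ to each dyadic piece of $w$, and sum using $s_c>\frac12$.

\medskip\noindent\textbf{Step 2, times of concentration.}
For dyadic $R\le\frac1{16}$ and a large constant $K$, let
\[
\Theta_R=\{t\in[1,T]:\cE(t,R)\ge KR^{-2\alpha}\}.
\]
By \eqref{int}, $\Theta_R$ is empty unless $R\ge1/N$. We claim that, for $K=K(p)$ large enough,
\begin{equation}\label{count}
\int_{\Theta_R}\cE(t,R)\,dt\lesssim RA .
\end{equation}
If $T-1<R$, this follows from \eqref{int}. Otherwise divide $[1,T]$ into intervals with lengths in $[R,2R]$. Let $\mathcal J$ be the family of those that meet $\Theta_R$, which we may assume is nonempty. For $J\in\mathcal J$ put
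\[
m_J=\sup_{t\in J}\cE(t,R)\ge KR^{-2\alpha}.
\]
For $t,t'\in J$, the local energy inequality gives
\[
\cE(t,R)\le\cE(t',3R)+CN^\alpha\|f\|_{L^1_tL^2_x(J\times B_{3/4})}.
\]
Average over $t'$ and sum over $J$ to obtain
\begin{equation}\label{mJ}
\sum_{J\in\mathcal J}m_J\lesssim\frac1R\sum_{J\in\mathcal J}\int_J\cE(t',3R)\,dt'+N^\alpha\cI .
\end{equation}
Now apply the localized form of Lemma \ref{l:mor} with
\[
h(t)=\min\Big(3R+\tfrac12\operatorname{dist}\big(t,\textstyle\bigcup\mathcal J\big),\ \tfrac14\Big).
\]
Since $h\ge\min(3/N,\frac14)$, we have $\|\chi Mv\|_{L^2}\lesssim N^\alpha$. So the boundary, cutoff and forcing terms contribute $O(A)$. Also $h=3R$ on each $J\in\mathcal J$, and
\[
\int_1^Th^{-1-2\alpha}dt\lesssim1+(\#\mathcal J)R^{-2\alpha}.
\]
Combining this with \eqref{mJ},
\[
\sum_Jm_J\le CA+C(\#\mathcal J)R^{-2\alpha}\le CA+\frac CK\sum_Jm_J,
\]
where $C$ does not depend on $K$. Fix $K\ge2C$. Then $\sum_Jm_J\lesssim A$, which implies \eqref{count}.

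\medskip\noindent\textbf{Step 3, the region near the origin.}
Let $m=2(p-1)/\nu$, and for dyadic $R\le\frac1{16}$ put
\[
a_R(t)=1_{\Theta_R}(t)\,R^{2/m}\big(\cE(t,R)/R\big)^{\frac2{p+3}} .
\]
We claim that
\begin{equation}\label{aR}
\|v(t)\|_{L^m(B_{1/16})}\lesssim1+\sum_Ra_R(t).
\end{equation}
Fix $t$, and let $R_*$ be the largest dyadic $R\le\frac1{16}$ with $t\notin\Theta_R$. For $R>R_*$, \eqref{ann} bounds the $L^m$ norm of $v$ on $\{R/2\le r\le R\}$ by $Ca_R(t)$.

On $B_{R_*}$ we have $\cE(t,R_*)\le KR_*^{-2\alpha}$. So \eqref{ann} and integration of $v_r$ give
\[
|v(t,r)|\lesssim R_*^{-\alpha}\big(1+\log(R_*/r)\big)^{1/2},\qquad\|v(t)\|_{L^m(B_{R_*})}\lesssim R_*^{\frac2m-\alpha}.
\]
The last quantity is $O(1)$ if $R_*=\frac1{16}$. Otherwise $t\in\Theta_{2R_*}$, and it is $O(a_{2R_*}(t))$. This proves \eqref{aR}.

By \eqref{int}, \eqref{count} and \eqref{exp},
\[
\int_1^Ta_R^{p-1}dt=R^{\nu-\beta}\int_{\Theta_R}\cE(t,R)^\beta dt\lesssim R^{-\nu}N^{2\alpha(\beta-1)}A=R^{-\nu}N^{1-2\nu-2\alpha}A .
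\]
Summing over $R\ge1/N$ by Minkowski's inequality, and using $A\ge N^{2\alpha}$,
\[
\int_1^T\|v(t)\|^{p-1}_{L^m(B_{1/16})}dt\lesssim N^{1-\nu-2\alpha}A .
\]
Since $\frac{p-1}m+\frac{1-\nu}2=\frac12$, H\"older's inequality and \eqref{w} give
\[
\big\||v|^{p-1}w\big\|_{L^1_tL^2_x([1,T]\times B_{1/16})}\lesssim\epsilon N^{-\alpha}A=\epsilon N^\alpha+\epsilon\,\cI .
\]
On $\frac1{16}\le r\le\frac34$, \eqref{out} and \eqref{w} bound the same norm by $C\epsilon N^{1-2\nu-s_c}\le C\epsilon N^\alpha$. Adding the contribution of $g$, we find $\cI\lesssim\epsilon N^\alpha+\epsilon\,\cI$. For small $\epsilon$, therefore,
\begin{equation}\label{inner}
\cI\lesssim\epsilon N^\alpha,\qquad\iint_{\Gamma\cap\{r\le3/4\}}|f||Sv|\,dx\,dt\lesssim\epsilon N^{2\alpha}.
\end{equation}

\medskip\noindent\textbf{Step 4, the region near the cone.}
Let $\partial_\pm=\partial_t\pm\partial_r$ and $\psi=r^{1/2}v$. Then
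\[
Sv=r^{1/2}\partial_+\psi+(t-r)v_t .
\]
Put
\[
\Psi=|\partial_+\psi|+(t-r)|v_t|,\qquad\cZ=\iint_{\Gamma\cap\{r\ge1/2\}}|f|\,\Psi\,dx\,dt .
\]
By \eqref{coer}, $\|\Psi(t)\|_{L^2(1/4\le r<t)}\lesssim N^\alpha$, so $\cZ$ is finite. Since $|Sv|\lesssim\Psi$, it remains to prove that $\cZ\lesssim\epsilon N^{2\alpha}$.

The equation for $v$ reads $\partial_-\partial_+\psi=r^{1/2}(f-F(v))+\frac14r^{-3/2}v$. Multiplying by $\partial_+\psi$,
\begin{equation}\label{char}
\tfrac12\partial_-(\partial_+\psi)^2+\partial_+\big(rG(v)\big)+\tfrac{p-1}2G(v)=\big(r^{1/2}f+\tfrac14r^{-3/2}v\big)\partial_+\psi .
\end{equation}
We integrate this against a weight depending on $t-r$, as in \cite{A}. For $0<\ell\le2$ let $\zeta=\min\big((t-r)_+/\ell,1\big)$, so that
\[
\partial_+\zeta=0,\qquad\partial_-\zeta=\frac2\ell\,1_{0<t-r<\ell}.
\]
Let $\eta(r)$ be a smooth cutoff, equal to $0$ for $r\le\frac14$ and to $1$ for $r\ge\frac12$. Multiply \eqref{char} by $\zeta\eta$ and integrate in $dr\,dt$ over $1\le t\le T$.

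By \eqref{coer}, the following are all $O(N^{2\alpha})$: the terms at $t=1$ and $t=T$, the terms containing $\eta'$, the term $\frac{p-1}2G(v)$, and the term $r^{-3/2}v\,\partial_+\psi$. The term containing $f$ is $O(N^\alpha\cI+\cZ)$. Using \eqref{inner}, we obtain
\[
\frac1\ell\iint_{\Gamma\cap\{0<t-r<\ell\}}\eta\,(\partial_+\psi)^2dr\,dt\lesssim N^{2\alpha}+\cZ .
\]

For dyadic $\ell\le2$ let $\Gamma_\ell=\Gamma\cap\{r\ge\frac12,\ \ell/2\le t-r<\ell\}$. The last estimate, \eqref{coer} and \eqref{w} give
\[
\|\Psi\|_{L^2(\Gamma_\ell)}\lesssim\ell^{1/2}(N^{2\alpha}+\cZ)^{1/2},\qquad\|w\|_{L^2(\Gamma_\ell)}\lesssim\epsilon N^{-s_c}\min\big(1,(N\ell)^{1/2}\big).
\]
Combine these with \eqref{out}, and recall that $\frac{1-\beta}2=-\nu$. Including the contribution of $g$,
\[
\cZ\lesssim\epsilon N^{2\alpha}+\epsilon N^{1-2\nu-s_c}(N^{2\alpha}+\cZ)^{1/2}\sum_\ell\ell^{-\nu}\min\big(1,(N\ell)^{1/2}\big).
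\]
Because $0<\nu<\frac12$, the sum is $O(N^\nu)$. Hence
\[
\cZ\lesssim\epsilon N^{2\alpha}+\epsilon N^\alpha(N^{2\alpha}+\cZ)^{1/2},
\]
and so $\cZ\lesssim\epsilon N^{2\alpha}$. Together with \eqref{inner}, this proves Theorem \ref{t:err}. \qed

\section{Concentration compactness argument}
We now know that every solution with data in $\cH$ lies in $X(\R)$. To prove \eqref{unif} it suffices, by \eqref{lin}, to bound $\|u\|_{X(\R)}$ uniformly on bounded sets of data.

\begin{lemma}\label{l:ref}
There is $0<\theta<1$ such that every free wave $z$ with data in $\cH$ satisfies
\[
\|z\|_X\lesssim\|\vec z(0)\|_\cH^{1-\theta}\Big(\sup_NN^{-\alpha}\|P_Nz\|_{L^\infty_{t,x}}\Big)^\theta .
\]
\end{lemma}
\begin{proof}
Call the supremum $\kappa$. For small $\gamma>0$ put
\[
\theta=\frac{\gamma}{\alpha+\gamma},\qquad W=\Big(\sum_NN^{2\gamma}|P_Nz|^2\Big)^{1/2}.
\]
Then $|z|\le\sum_N\min(\kappa N^\alpha,N^{-\gamma}W)\lesssim\kappa^\theta W^{1-\theta}$. The pair $(a,b)=(1-\theta)(p,\rho)$ satisfies $4<a\le b$ and $\frac1a+\frac2b=\alpha+\gamma$. So Theorem \ref{t:str} gives $\|W\|_{L^a_tL^b_x}\lesssim\|\vec z(0)\|_\cH$.
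\end{proof}

Let $A_*$ be the supremum of the radii of those balls in $\cH$, centered at $0$, on which $\|u\|_X$ is bounded. By (b), $A_*>0$. Suppose that $A_*<\infty$. Choose solutions $u_n$ with
\[
\limsup_n\|\vec u_n(0)\|_\cH\le A_*,\qquad\|u_n\|_X\to\infty,
\]
and let $z_n$ be the free waves with the same data. Below, constants may depend on this sequence, and we pass to subsequences freely.

By (b), $\|z_n\|_X\gtrsim1$. By Lemma \ref{l:ref}, after rescaling and translating in time, $|P_1z_n(0,x_n)|\gtrsim1$ for some points $x_n$. The radial Sobolev inequality forces $|x_n|\lesssim1$. Hence $\vec z_n(0)\rightharpoonup\vec Z(0)\ne0$ for some free wave $Z$. The data are now prescribed at times $\tau_n\to\tau\in[-\infty,\infty]$.

Put $y_n=z_n-Z$. Then $\vec y_n(0)\rightharpoonup0$ and
\[
\limsup_n\|\vec y_n(\tau_n)\|_\cH^2\le A_*^2-\|\vec Z(0)\|_\cH^2 .
\]
So the solutions $V_n$ with $\vec V_n(\tau_n)=\vec y_n(\tau_n)$ are bounded in $X(\R)$, and therefore in all the norms of \eqref{lin}. Let $U$ be the solution that agrees with $Z$ at time $\tau$, or scatters to $Z$ at $\tau$ if $\tau$ is infinite. Then $U\in X(\R)$ and $\|\vec U(\tau_n)-\vec Z(\tau_n)\|_\cH\to0$.

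By the Rellich and Arzel\`a--Ascoli theorems, $V_n$ converges in $L^2_{loc}$ and almost everywhere to some $V\in X(\R)$. Since $\frac32(p-1)>p$, also $F(V_n)\to F(V)$ in $L^1_{loc}$. Passing to the limit in Duhamel's formula, in the sense of distributions, gives
\[
V(t)=-\int_\tau^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(V(t'))\,dt' .
\]
If $\tau$ is infinite, large $|t'|$ contribute uniformly little after testing. Indeed, $F(V_n)$ is bounded in $Y$, and a free wave with $C_c^\infty$ data tends to zero in $L^{(\rho/p)'}_x$. By uniqueness, $V=0$.

Interpolating with the bound in $X$, we see that $V_n\to0$ locally in $L^a_tL^b_x$ whenever $a<p$ and $b<\rho$. Approximating $U$ in $X$ by bounded functions of compact support, we conclude that
\[
\|F(U+V_n)-F(U)-F(V_n)\|_Y\lesssim\big\||U|^{p-1}|V_n|+|U||V_n|^{p-1}\big\|_Y\to0 .
\]
Now (c), with $\tilde u=U+V_n$ and $t_0=\tau_n$, shows that $\|u_n\|_X$ is bounded. This is a contradiction. Hence $A_*=\infty$, and Theorem \ref{t:main} is proved. \qed

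\end{document}
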